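\documentclass[12pt, reqno, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\Xs{\mathscr{X}}
\def\Rs{\mathscr{R}}
\def\eps{\varepsilon}
\def\SO{{\rm SO}}
\def\dist{{\rm dist}}
\def\sym{{\rm sym}}

\begin{document}

\title[Existence and Approximation of Atomistic Dislocations]{Existence of Dislocations in Frame-Indifferent Atomistic Models and Convergence of Their Atomistic/Continuum Approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{dislocations, ground states, quasicontinuum method, a posteriori existence, Frank's rule}

\begin{abstract}
We prove that edge dislocations exist as ground states of infinite planar particle systems with finite-range, frame-indifferent interactions that crystallize in a Bravais lattice. Examples include stiff Morse potentials. A Burgers vector occurs if it satisfies Frank's rule strictly, and does not occur if it violates the rule. The proof yields {\it a priori} and {\it a posteriori} convergence theorems for atomistic/continuum approximations, which assume neither existence nor stability of an atomistic solution. The results extend to straight dislocations in three dimensions.
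\end{abstract}

\maketitle

\section{Introduction}

Quasicontinuum (QC) methods \cite{LO,TOP} resolve the core of a crystal defect atom by atom and treat the rest of the crystal as an elastic continuum. Dislocations are among their principal applications. The pattern of their error analysis can be seen in Ortner's study \cite{Ortner} of a one-dimensional chain: near every stable atomistic equilibrium that is smooth in the continuum region there is a QC equilibrium, and conversely. The stability hypothesis is verified there for elastic states, while defects are left for future work.

This theory has since been carried to two and three dimensions \cite{EOS,LOSV,OLOV}. Its {\it a priori} results all start by assuming that the atomistic problem has a stable solution. For a dislocation, the solution is assumed to be the Volterra field of linear elasticity plus a corrector of finite energy \cite{BH,EOS}. The difficulty of verifying such assumptions is stressed in \cite{OLOV}. Existence is known for screw dislocations in scalar anti-plane models \cite{ADGP,HO}, and dislocations are built into geometrically linear models with integer slip variables \cite{AO,GT}. We know of no existence theorem for an edge dislocation in a frame-indifferent system of interacting particles. The energy is infinite, the core is not a small perturbation of a lattice, and voids and rotated grains compete with the elastic field.

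The purpose of this paper is to prove such a theorem. We use no reference configuration and prescribe no slip plane. The only substantial hypothesis is that the perfect lattice is a non-degenerate minimizer of the energy, and we verify it for a class of pair potentials. Let $\Theta(b)$ be the prelogarithmic energy factor of linear elasticity for a Burgers vector $b$. Theorem \ref{th:main} shows that, if
\[
\Theta(b)<\Theta(b_1)+\dots+\Theta(b_n)
\]
for every splitting of $b$ into $n\ge2$ non-zero lattice vectors, then there is a dislocation with Burgers vector $b$ whose energy cannot be lowered by moving, adding or removing finitely many atoms. It has a bounded core and the far field postulated in \cite{EOS}. If some splitting gives the opposite strict inequality, there is no such dislocation. This is Frank's rule \cite{HL}, derived here from a particle model.

The dislocation is obtained as a limit of finite problems. In the spirit of \cite{Ortner}, the main step is an {\it a posteriori} existence result, Theorem \ref{th:apost}, which applies to minimizers of any energy-based coupling scheme. We do not prove that the hessian at the dislocation is coercive, and so we obtain convergence without a rate.

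\subsection*{Outline}
Section \ref{sec:model} introduces the model, verifies its hypotheses for pair potentials, and constructs lattice coordinates away from defects. In Section \ref{sec:cons} we compare the atomistic and elastic energies of an annulus. Section \ref{sec:stab} shows that the core of a minimizer cannot spread, which replaces the usual linear stability estimate. Section \ref{sec:exist} contains the existence and convergence theorems and their three-dimensional versions.

\section{Atomistic Model and Continuum Approximation}
\label{sec:model}

\subsection{The particle model}
Fix a hard-core distance $a>0$. A {\em configuration} is a set $X\subset\R^2$ whose points, the {\em atoms}, have mutual distances at least $a$. The set $\Xs$ of configurations is compact under local convergence, that is, vague convergence of the counting measures. Each atom $x\in X$ has a site energy $V(X,x)$.
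\begin{enumerate}
\item[(V1)] $V$ is continuous, is invariant under translations and rotations, and depends only on the atoms within a fixed distance of $x$.
\end{enumerate}

Let $L$ be a Bravais lattice whose shortest vectors are longer than $a$. We choose units so that its cell has area one. Fix a radius $r_1$ that exceeds the range of $V$ and twenty cell diameters, and is not the length of a lattice vector. Let $B_r(z)$ denote open discs, $B_r=B_r(0)$, and $\Rs=L\cap B_{r_1}\setminus\{0\}$. Fix $\eps_1>0$ so small that moving the points of $L$ by at most $2\eps_1$ keeps their distances above $a$ and takes none across $\partial B_{r_1}$. The {\em misfit} $m(X,x)$ is the least $\eps\le\eps_1$ for which
\begin{equation}\label{eq:patch}
X\cap B_{r_1}(x)=\{x\}\cup\{x+Q(\rho+g_\rho):\rho\in\Rs\}
\end{equation}
with $Q\in\SO(2)$ and $\max|g_\rho|\le\eps$. If there is no such $\eps$, then $m(X,x)=\eps_1$. We assume:
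\begin{enumerate}
\item[(V2)] In the situation \eqref{eq:patch}, $V(X,x)=v(g)$, where $v\in{\rm C}^3$ and $v(0)=0$.
\item[(V3)] $V\ge0$, and there are $r_2,c>0$ such that
\[
\sum_{x'\in X\cap B_{r_2}(x)}V(X,x')\ge c\,m(X,x)^2\qquad\text{for all } x\in X\in\Xs .
\]
\end{enumerate}
Condition (V3) is a quantitative form of crystallization. It does not penalize empty space, so voids and cracks cost only surface energy.

We write $E(X;U)=\sum_{x\in X\cap U}V(X,x)$. If $X$ and $X'$ agree outside a bounded set, the difference $E(X')-E(X)$ of their total energies is well defined. We call $X$ a {\em ground state} if this difference is non-negative for every such $X'\in\Xs$.

\subsection{The Volterra field and Frank's rule}
Since $v\ge0=v(0)$, we have $v(g)=q(g)+O(|g|^3)$ for a quadratic form $q\ge0$. We denote the associated bilinear form by $q(\cdot,\cdot)$. For $h:L\to\R^2$ let $Dh(\ell)=(h(\ell+\rho)-h(\ell))_{\rho\in\Rs}$. Applying (V3) to the lattice displaced by $th$ and letting $t\to0$ gives
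\begin{equation}\label{eq:lincoer}
\sum_{\ell\in L,\,|\ell|\le r_2}q(Dh(\ell))\ge c\min_{\Omega=-\Omega^T}\sum_{\rho\in\Rs}|D_\rho h(0)-\Omega\rho|^2 .
\end{equation}
The linearized Cauchy--Born energy density $W(G)=q((G\rho)_{\rho\in\Rs})$ therefore satisfies $W(G)\ge c|\sym\,G|^2$.

In polar coordinates, define
\[
\Theta(b)=\min\Big\{\int_0^{2\pi}W\big(p\otimes e_r+k(\theta)\otimes e_\theta\big)\,d\theta\;:\;p\in\R^2,\ \int_0^{2\pi}k\,d\theta=b\Big\}.
\]
The integral is coercive in $(p,k)\in\R^2\times L^2$, so $\Theta$ is a positive definite quadratic form. It is invariant under the rotations that preserve $L$. The minimizer defines the multivalued {\em Volterra field} $u_b=p\log|z|+\int_0^\theta k$, with gradient $G_b$ and stress $\sigma_b=DW(G_b)$. The Euler--Lagrange equations say that $|z|\sigma_be_\theta$ is constant and that $\sigma_be_r$ has mean zero on circles. Hence $G_b$ is smooth for $z\neq0$, homogeneous of degree $-1$ and linear in $b$, and
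\begin{equation}\label{eq:volterra}
{\rm div}\,\sigma_b=0\quad(z\ne0),\qquad\int_{\partial B_r}\sigma_be_r=0 .
\end{equation}

A configuration $X$ is a {\em dislocation with Burgers vector} $b\in L\setminus\{0\}$ if, after a rigid motion and outside some disc,
\begin{equation}\label{eq:disl}
X=\{z:\ z-u_b(z)-w(z)\in L\},
\end{equation}
where $w$ is single-valued and Lipschitz, and $z\mapsto\|\nabla w\|_{L^\infty(B_{3r_1}(z))}$ is square integrable.

Consider the splittings $b=b_1+\dots+b_n$ into $n\ge2$ non-zero lattice vectors. We say that $b$ {\em satisfies Frank's rule strictly} if $\Theta(b)<\sum_j\Theta(b_j)$ for all of them. By discreteness there is then $\gamma>0$ such that
\begin{equation}\label{eq:frank}
\textstyle\Theta(b)+\gamma\le\sum_j\Theta(b_j)\qquad\text{for all splittings.}
\end{equation}
We say that $b$ {\em violates} the rule if $\Theta(b)>\sum_j\Theta(b_j)$ for some splitting. The vectors that satisfy the rule strictly generate $L$: among the cheapest ways of writing a given vector as a sum, take one with the most terms.

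\subsection{Pair interactions}
In this subsection $L$ is the triangular lattice, we normalize its spacing to one, and $a\in[0.94,0.96]$. The energy is $\sum_{\{x,x'\}}\phi(|x-x'|)+\mu\#X$, where $-\mu$ is the energy per atom of $L$. Moving long-range terms onto nearest-neighbour bonds, as we do below, is an idea of Theil \cite{Theil}.

\begin{proposition}\label{th:pair}
For every $r_c$ there is $\kappa>0$ with the following property. Let $\phi=\phi_0+\phi_1$, with $\phi_0,\phi_1\in{\rm C}^3([a,\infty))$, where
\begin{gather*}
\phi_0(1)=-1,\quad \phi_0(r)\ge-1+(r-1)^2\ \text{ on }[a,1.05],\quad \phi_0=0\ \text{ on }[1.05,\infty),\\
\phi_1=0\ \text{ on }[r_c,\infty),\quad\|\phi_1\|_{{\rm C}^2}\le\kappa,\quad\textstyle\sum_{\rho\in L\setminus\{0\}}|\rho|\phi_1'(|\rho|)=0 .
\end{gather*}
Then there is a site energy satisfying {\rm(V1)--(V3)} that has the same energy differences as the pair model.
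\end{proposition}

\begin{proof}
Constants in this proof depend only on $r_c$ and on the radii indicated. The pair energy is the sum over all atoms of $e(x)+P(x)$, where $e(x)=3+\frac12\sum_{x'}\phi_0(|x-x'|)$ and $P(x)$ is $\frac12\sum_{x'}\phi_1(|x-x'|)$ minus its value on $L$. Let $0\le\zeta\le1$ be smooth, equal to one on $[0,1]$ and to zero on $[2,\infty)$. Put $S_r(x)=\sum_{x'\in X}\zeta(|x-x'|/r)e(x')$.

{\it 1. Nearest neighbours:} Call two atoms bonded if their distance is at most $1.05$. Two bonds at an atom enclose an angle larger than $2\pi/7$, so the number $n(x)$ of bonds at $x$ is at most six. Thus
\[
e(x)\ge\tfrac12(6-n(x))+\tfrac12\sum_{\text{bonds }\beta\ni x}(|\beta|-1)^2 .
\]
Suppose $S=S_{r+3}(x)$ is small. Then each atom in $B_{r+1}(x)$ has six neighbours at distance $1+O(\sqrt S)$, and their mutual distances are at least $1-O(\sqrt S)$. All six angles are therefore $\pi/3+O(\sqrt S)$. Adjacent hexagons share triangles, and the hard core leaves no room for other atoms. Hence $X$ is within $C_r\sqrt S$ of a rigid copy of $L$ in $B_r(x)$.

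{\it 2. The tail:} Let $H$ be a hexagonal patch of $L$, centred at $0$ and containing $L\cap B_{r_c+1}$. Choose $r$ with $H\subset B_{r-4}$. The bonds of $H$ make it infinitesimally rigid, so the linearization of $P$ at $L$ is a combination of their elongations. By step 1, if $S_r(x)\le2s_1$ for a small constant $s_1$, then
\[
P(x)=\sum_\beta c_\beta(|\beta|-1)+O(\kappa S_r(x)),\qquad|c_\beta|\le C\kappa,
\]
where $\beta$ runs over the bonds of the copy of $H$ around $x$. By averaging we make the $c_\beta$ invariant under rotation by $\pi/3$. Testing with a dilation gives $\sum c_\beta=0$. By symmetry, the sum over the bonds of any one direction also vanishes.

Now transfer the amount $\zeta(S_r(x)/s_1)c_\beta(|\beta|-1)$ from $x$ to the two ends of $\beta$, in equal parts. Denote the modified tail by $\tilde P$. If $S_{4r}(x)\le s_1$, all transfers involving $x$ have full weight, and those received by $x$ cancel. In this case $|\tilde P(x)|\le C\kappa S_{4r}(x)$. Otherwise the same bound follows from $|\tilde P|\le C\kappa$.

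{\it 3. Conclusion:} Put
\[
V(X,x)=\tilde P(x)+\nu S_{4r}(x)+e(x)\Big(1-\nu\sum_{x'\in X}\zeta\big(|x-x'|/(4r)\big)\Big),
\]
with $\nu>0$ so small that the last bracket is at least $\frac12$. We have only transferred energy between nearby atoms, so energy differences are unchanged. Conditions (V1) and (V2) hold by construction. If $C\kappa\le\nu$, then $V\ge e/2$, and (V3) follows from step 1.
\end{proof}

\begin{remark}\label{rem:morse}
The proposition covers the Morse potential $e^{-2\lambda(r-1)}-2e^{-\lambda(r-1)}$ for all large $\lambda$, with $a=0.95$ and any fixed smooth cut-off that equals one on $[0,2]$. Indeed, the energy per atom of $r_*L$ is critical for some $r_*$ exponentially close to $1$. Let $\tilde\zeta$ be a smooth cut-off equal to one on $[0,1.02]$ and to zero beyond $1.04$, and set $\phi_0(r)=\tilde\zeta(r)\big(\phi(r)-\phi'(r_*)(r-r_*)\big)$. Then $\phi_1$ is exponentially small in ${\rm C}^2$ and is stress-free on $r_*L$. Also $\phi_0(r)-\phi_0(r_*)\ge2(r-r_*)^2$ on $[0.95,1.06]$, because $\phi''\ge c\lambda^2$ for $|r-1|\le1/(2\lambda)$ and $\phi\ge-0.85$ elsewhere. It remains to rescale length and energy.

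For large $\lambda$, deleting an atom that has a neighbour within distance $0.97$ lowers the energy. In a ground state the hard core is therefore inactive, and all forces balance exactly.
\end{remark}

\subsection{Further notation and two auxiliary results}
Fix a small threshold $\eps_0<\eps_1$. An atom is a {\em defect} if $m(X,x)>\eps_0$, and {\em regular} otherwise. Given a centre $z$, usually taken as the origin, we write
\[
A(s,t)=B_t(z)\setminus B_s(z),\qquad E_z(r)=E(X;B_r(z)),\qquad\hat E(s,t)=E(X;A(s/4,4t)).
\]
Up to the end of Section \ref{sec:cons}, the constants in $C$, $c$, $O(\cdot)$ and $\lesssim$ depend only on $V$, and in particular not on $\eps_0$. Later they may also depend on $\eps_0$ and on the Burgers vectors named in the statement. Inner radii $s$ are always at least $s_0$, a large constant with the same dependence.

Following the Eulerian viewpoint of \cite{LM}, we describe configurations by lattice coordinates. A {\em chart} of $X$ on $U$ is a Lipschitz map $\psi:U\to\R^2/L$ with $X\cap U=\psi^{-1}(0)$, such that on each disc of radius $3r_1$ the gradient $\nabla\psi$ is within $\eps_2$ of a single rotation. Here $\eps_2$ is a small fixed constant, and $\eps_0\ll\eps_2$. We write $\psi(z)=z-u(z)$ and
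\[
\delta(z)=\|\nabla u\|_{L^\infty(B_{3r_1}(z))}\lesssim1 .
\]
The {\em Burgers vector} of a loop is the circulation of $\nabla u$, an element of $L$.

For an atom $x$ and $\rho\in\Rs$, let $x_\rho$ be the nearby atom whose lattice coordinate exceeds that of $x$ by $\rho$. Put $D_\rho h(x)=h(x_\rho)-h(x)$, using a local branch if $h$ is multivalued. Then
\begin{equation}\label{eq:bond}
x_\rho-x=\rho+D_\rho u(x),\qquad m(X,x)\lesssim\delta(x),\qquad V(X,x)\lesssim\delta(x)^2 .
\end{equation}

We call an open connected set {\em crystalline} if it contains an atom and has no defect within distance $10r_1$. Let $\Gamma$ be the group of orientation-preserving isometries of $L$.

\begin{lemma}\label{th:chart}
Let $U$ be crystalline. On the universal cover of $U$ there is a piecewise affine map $\tilde\psi$ into $\R^2$ such that $\tilde\psi^{-1}(L)$ is the lift of $X\cap U$, and $\dist(\nabla\tilde\psi,\SO(2))\lesssim m(X,x)$ on each triangle with vertex $x$. Traversing a loop changes the labels $\tilde\psi(x)$ by an element of $\Gamma$, its holonomy. If all holonomies are translations, then $\tilde\psi$ descends to a chart on $U$.
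\end{lemma}

\begin{proof}
A point within $r_1/2$ of a regular atom is within $r_1/10$ of an atom. By connectedness, every point of $U$ is within $r_1/10$ of an atom.

Each regular atom $x$ labels the atoms in $B_{r_1}(x)$ by lattice points, through \eqref{eq:patch}. If $x,x'$ are regular and $|x-x'|\le r_1/2$, their patches share a full cell. Since $\eps_0$ is small, the two labellings then differ by a unique element of the discrete group $\Gamma$. Labels can thus be continued along paths, and the result depends only on the homotopy class of the path.

Triangulate $L$ by halving its cells. The triples of nearby atoms whose labels form one of these triangles are small perturbations of rigid copies of them, and so they triangulate the cover. Let $\tilde\psi$ be the affine interpolant of the labels. Translations preserve the triangulation, which gives the last claim.
\end{proof}

We use the geometric rigidity theorem \cite[Thm.~3.1]{FJM} in its $L^p$ form \cite{CS}. If $U\subset\R^d$ is a bounded Lipschitz domain and $1<p<\infty$, then every $y\in W^{1,p}(U;\R^d)$ satisfies
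\begin{equation}\label{eq:fjm}
\|\nabla y-Q\|_{L^p(U)}\le C(U,p)\,\|\dist(\nabla y,\SO(d))\|_{L^p(U)}
\end{equation}
for some rotation $Q$. The constant is scale invariant. At the cost of a factor, $Q$ may be taken to be a rotation nearest to the mean of $\nabla y$.

An annulus $A(s,t)$, with $t\ge2s$, is {\em clean} if $A(s/2,2t)$ contains no defect. The next lemma is a discrete version of the uniform rigidity estimate of Scardia and Zeppieri \cite{SZ}.

\begin{lemma}\label{th:rigid}
Let $A(s,t)$ be clean and contain an atom. Then $X$ has a piecewise affine chart on $A(3s/4,3t/2)$. After a rotation of $X$ about the centre, this chart and its Burgers vector $b$ satisfy
\begin{equation}\label{eq:rigid}
\|\delta\|_{L^2(A(s,t))}^2\lesssim\hat E,\qquad\|\delta\|_{L^3(A(s,t))}^3\lesssim\eps_0\hat E,\qquad|b|^2\log(t/s)\lesssim\hat E,
\end{equation}
where $\hat E=\hat E(s,t)$.
\end{lemma}

\begin{proof}
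Cover $A(3s/4,3t/2)$ by annuli $A_0,\dots,A_K$ whose inner radii double and whose radius ratios lie in $[4,8]$.

Apply \eqref{eq:fjm} to a chain of overlapping half-annuli that winds one and a half times around $A_0$. In the root mean square, $\nabla\tilde\psi$ is within $O(\eps_0)$ of one rotation along the whole chain. Comparing the two sheets shows that the rotational part of the holonomy is within $O(\eps_0)$ of the identity. It belongs to a finite group, so it is the identity. Lemma \ref{th:chart} now gives a chart $\psi$.

Let $Q_k$ be a rotation nearest to the mean of $\nabla\psi$ on $A_k$. For $p=2,3$, let $\mu_k$ be the $\ell^p$-norm of $m$ over the vertices of the triangles that meet $A_k$. By \eqref{eq:fjm} on half-annuli, $\|\nabla\psi-Q_k\|_{L^p(A_k)}\lesssim\mu_k$. Hence $|Q_k-Q_{k+1}|\lesssim(2^ks)^{-2/p}(\mu_k+\mu_{k+1})$, and
\begin{equation}\label{eq:chain}
\|\nabla\psi-Q_K\|_{L^p(A_k)}\lesssim\sum_{j\ge k}2^{2(k-j)/p}\mu_j .
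\end{equation}
Rotate $X$ so that $Q_K=I$. Since $\nabla\psi$ is constant on shape-regular triangles of unit size, Young's convolution inequality gives $\|\delta\|_{L^p(A(s,t))}^p\lesssim\sum_k\mu_k^p$. The first two bounds follow from (V3) and $m\le\eps_0$. For the third, integrate $|b|^2/(2\pi r)\le\int_{\partial B_r}|\nabla u|^2$ over $r$.
\end{proof}

\section{Consistency}
\label{sec:cons}

The next theorem compares the atomistic energy of an annulus with that of the Volterra field. The strain is not required to be pointwise small. Let $t\ge4s$, and let $0\le\chi\le1$ be a smooth radial function that equals one on $A(2s,t/2)$, is supported in $A(3s/2,2t/3)$, and satisfies $|\nabla^j\chi|\lesssim|z|^{-j}$ for $j=1,2$.

\begin{theorem}[Consistency]\label{th:cons}
Let $z-u$ be a chart of $X$ on $A(3s/4,3t/2)$ with Burgers vector $b$, and let $w=u-u_b$. Then
\begin{multline*}
\Big|\sum_{x\in X}\chi(x)\big[V(X,x)-q(Dw(x))\big]-\Theta(b)\log\frac ts\Big|\\
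\lesssim(1+|b|)^3+\|\delta\|_{L^3(A(s,t))}^3+|b|\,\|\delta\|_{L^2(A(s,2s)\cup A(t/2,t))}.
\end{multline*}
\end{theorem}

\begin{proof}
The function $w$ is single-valued, and $|\nabla w|\lesssim\delta+\beta/|z|$, where $\beta=|b|$. The preimages of the cells of $L$ assign to each atom $x$ a cell of diameter at most $r_1$ and area $1+O(\delta)$. In estimates at $x$, the value of $\delta$ may be taken at any point of this cell, so sums of error terms are bounded by the corresponding integrals. We call a term {\em negligible} if it is $O((1+\beta)^3|x|^{-3}+\delta^3)$. The sum of negligible terms is bounded by the right-hand side of the claim.

{\it 1. Expansion:} By \eqref{eq:bond} and (V2), $V(X,x)=q(Du(x))+O(\delta^3)$. This is Taylor's theorem if $\delta$ is small, and is trivial otherwise. Let $G(x)=(G_b(x)\rho)_{\rho\in\Rs}$. By \eqref{eq:bond},
\[
Du_b(x)=G(x)+O\big(\beta|x|^{-2}+\beta|x|^{-1}\delta\big).
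\]
Young's inequality now gives, up to negligible terms,
\[
V(X,x)=W(G_b(x))+2q(G(x),Dw(x))+q(Dw(x)).
\]
Replacing $\chi W(G_b)$ at $x$ by its integral over the cell of $x$ causes a negligible error. Moreover, $\int\chi W(G_b)=\Theta(b)\log(t/s)+O(\beta^2)$.

{\it 2. The cross term:} Let $\sigma_\rho(z)$ be the derivative of $q$ with respect to $g_\rho$ at $G(z)$, so that $\sigma_b=\sum_\rho\sigma_\rho\otimes\rho$. The maps $x\mapsto x_\rho$ and $x\mapsto x_{-\rho}$ are inverse to each other. Summation by parts and \eqref{eq:volterra} therefore give
\begin{align*}
2\sum_x\chi\,q(G,Dw)&=\sum_xw(x)\cdot\sum_\rho\big[(\chi\sigma_\rho)(x_{-\rho})-(\chi\sigma_\rho)(x)\big]\\
&=\sum_xw(x)\cdot\big[-\sigma_b\nabla\chi+O(\beta|x|^{-3}+\beta|x|^{-2}\delta)\big].
\end{align*}
Subtract a constant so that $w$ vanishes at a point of $\partial B_s$. Morrey's inequality on dyadic annuli gives $|w(z)|\lesssim|z|^{1/3}(\|\delta\|_{L^3}+\beta)$. Since $|z|^{-8/3}\in L^1$ and $|z|^{-5/3}\in L^{3/2}$ at infinity, the error terms sum to at most
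\[
C\beta(\|\delta\|_{L^3}+\beta)(1+\|\delta\|_{L^3})\lesssim(1+\beta)^3+\|\delta\|_{L^3}^3 .
\]
Replacing $\sum_xw\cdot\sigma_b\nabla\chi$ by $\int w\cdot\sigma_b\nabla\chi$ causes errors of the same form, together with negligible ones.

This integral is supported in the two end annuli. By \eqref{eq:volterra}, we may subtract from $w$ its mean on each of them. Poincar\'e's inequality then bounds the integral by $C\beta\|\nabla w\|_{L^2}$ on the end annuli, and hence by $C\beta(\|\delta\|_{L^2}+\beta)$.
\end{proof}

\begin{remark}\label{rem:energy}
For a dislocation, \eqref{eq:disl} is a chart outside a large disc, $\delta\in L^3$, and the norms on the end annuli are bounded. Theorem \ref{th:cons} gives
\begin{equation}\label{eq:log}
E(X;B_r)=\Theta(b)\log r+O(1)\qquad\text{as }r\to\infty .
\end{equation}
\end{remark}

\section{Stability}
\label{sec:stab}

We say that $X$ is {\em $\omega$-minimal} in an open set $U$, where $0\le\omega\le1$, if
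\begin{equation}\label{eq:minimal}
E(X')-E(X)\ge-\omega(1+h)
\end{equation}
whenever $X'\in\Xs$ differs from $X$ only in a compact subset of $U$ and every defect of $X'$ lies within distance $h$ of a defect of $X$. For $\omega=0$ we impose no condition on the defects of $X'$. Thus a ground state is $0$-minimal in $\R^2$.

\subsection{A comparison estimate}

\begin{lemma}\label{th:fill}
Let $X$ be $\omega$-minimal in $B_{8s}(z)$, where either $\omega=0$ or $z$ is a defect. Let $A(s,2s)$ be clean, and write $\hat E=\hat E(s,2s)$.
\begin{enumerate}
\item[(i)] If $A(s,2s)$ contains no atom or has Burgers vector $0$, then $E_z(s)\le C\hat E+\omega$.
\item[(ii)] If it has Burgers vector $b_1+\dots+b_n$ with $b_j\in L$, where $n=1$ or $\omega=0$, then
\[
E_z(s)\le\sum_j\Theta(b_j)\log s+C(1+\hat E).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=0$. If the annulus contains no atom, delete all atoms in $B_s$. This creates no defect, so $E_z(s)\le\omega$.

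If $\hat E\ge c_1s$, for a small constant $c_1$ fixed below, we again delete the atoms in $B_s$. Only $O(s)$ of the remaining atoms are affected, and \eqref{eq:minimal} gives $E_z(s)\lesssim s\lesssim\hat E$.

In the remaining case, take the chart $z-u$ of Lemma \ref{th:rigid}. Choose $r\in(5s/4,7s/4)$ such that
\begin{equation}\label{eq:layer}
\int_{||z|-r|<10r_1}\delta^2\lesssim\hat E/s .
\end{equation}
In particular, $|\nabla u|\lesssim\sqrt{c_1}$ within distance $9r_1$ of $\partial B_r$.

In case (i), put $u_*=0$. In case (ii), choose points $z_1=0,z_2,\dots,z_n$ in $B_{s/4}$ with mutual distances at least $s/(4n)$, and put $u_*=\sum_ju_{b_j}(\cdot-z_j)$. Then $w=u-u_*$ is single-valued near $\partial B_r$. Let $\bar w$ be its mean on $\partial B_r$, and extend it inwards by
\[
\tilde w(z)=\bar w+\max\{0,\,2|z|/r-1\}\,\big(w(rz/|z|)-\bar w\big).
\]
Define $X'$ to be $X$ outside $B_r$. Inside $B_r$ let it be $\{z:z-u_*-\tilde w\in L\}$, with the discs $B_{r_3}(z_j)$ left empty in case (ii). Take $r_3$ and $s_0$ large and $c_1$ small. Then we have a chart of $X'$ on $B_{r+6r_1}$ outside these discs. Hence $X'\in\Xs$, and its only new defects lie within distance $r_3+3r_1$ of the $z_j$. In case (i) it has no new defects.

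By \eqref{eq:layer}, $|w-\bar w|^2\lesssim\hat E$ on $\partial B_r$ in case (i), and $|w-\bar w|^2\lesssim1+\hat E$ in case (ii). Together with \eqref{eq:layer} and \eqref{eq:bond}, this bounds the energy of $X'$ in $A(r/2-3r_1,r+r_1)$ by $C\hat E$ in case (i), and by $C(1+\hat E)$ in case (ii). Further inside, $\tilde w$ is constant, and in case (i) the energy vanishes.

In case (ii), $\nabla u_*=G_{b_j}(\cdot-z_j)+O(1/s)$ in $B_{s/(8n)}(z_j)$. Theorem \ref{th:cons} bounds the energy in $B_{s/(32n)}(z_j)$ by $\Theta(b_j)\log s+C$. The other atoms further inside have $V\lesssim s^{-2}$ and contribute $O(1)$. The claims follow from \eqref{eq:minimal} and $V\ge0$.
\end{proof}

\subsection{The energy near a defect}
The following bound is an analogue of the clearing-out lemmas of Ginzburg--Landau theory \cite{BBH,Struwe}.

\begin{lemma}\label{th:clear}
There are $\eta,\omega_0,r_4>0$ such that, if $z$ is a defect and $X$ is $\omega_0$-minimal in $B_r(z)$ with $r\ge r_4$, then $E_z(r)\ge\eta\log r$.
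\end{lemma}

\begin{proof}
Let $s_0\le s\le r/8$, and suppose that $\hat E(s,2s)<\eta'$ for a small constant $\eta'$. By (V3) the annulus $A(s,2s)$ is clean. If it contains an atom, its Burgers vector satisfies $|b|^2\lesssim\eta'$ by \eqref{eq:rigid}, and so is zero. Lemma \ref{th:fill}(i) gives $E_z(s)\le C\eta'+\omega_0$. But $E_z(s)\ge c\eps_0^2$ by (V3), which is a contradiction if $\eta'$ and $\omega_0$ are small. Thus $\hat E(s,2s)\ge\eta'$ for all such $s$, and we sum over $s=32^ks_0$.
\end{proof}

\subsection{Confinement of the core}
Let $b$ satisfy Frank's rule strictly, and let $\alpha>0$. We consider configurations with the following properties.
\begin{enumerate}
\item[(A1)] $X$ is $\omega$-minimal in $B_R$.
\item[(A2)] All defects of $X$ in $B_R$ lie in $B_{R^{2/3}}$.
\item[(A3)] The annulus $A(R/8,R/4)$ about $0$ is crystalline, with Burgers vector $b$.
\item[(A4)] $E(X;B_R)\le R^\alpha$.
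\end{enumerate}

\begin{theorem}[Confinement]\label{th:core}
Let $\eps_0$ be sufficiently small, depending on $V$ and $b$. There are $\alpha,R_0,r_0,C>0$ such that, if {\rm(A1)--(A4)} hold with $R\ge R_0$ and $\omega\le\omega_0$, then $X$ has a defect $x_0\in B_R$, all its defects in $B_R$ lie in $B_{r_0}(x_0)$, and
\[
E_{x_0}(r)\le\Theta(b)\log r+C\qquad\text{for }1\le r\le R^{3/4}.
\]
\end{theorem}

\begin{proof}
If there were no defect in $B_R$, the disc $B_{R/2}$ would be crystalline and every loop in it would have trivial holonomy. This contradicts (A3). Let $x_0$ be a defect in $B_R$, and let $\Delta\le2R^{2/3}$ be the diameter of the set of these defects.

{\it 1. Upper bound:} Put $F(r)=E_{x_0}(r)-\Theta(b)\log r$. For $\Delta+s_0\le r\le R/64$, the annulus $A(4r,8r)$ about $x_0$ is clean and has Burgers vector $b$. Lemma \ref{th:fill}(ii), with $n=1$, gives
\[
F(r)\le C+C\big(F(32r)-F(r)\big).
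\]
Hence $F(r)\le\theta F(32r)+C$ for a constant $\theta<1$; this is Widman's hole-filling argument \cite{Widman}. If $r\le R^{3/4}$, we can iterate $k$ times with $32^k\ge R^{1/4}/64$. By (A4), $F(r)\le C+\theta^kR^\alpha$. For small $\alpha$ we conclude that
\begin{equation}\label{eq:upper}
E_{x_0}(r)\le\Theta(b)\log r+C\qquad\text{for }\Delta+s_0\le r\le R^{3/4}.
\end{equation}
It remains to bound $\Delta$. We suppose that $T=\log\Delta$ is large, and derive a contradiction by a simple version of the ball construction \cite{Jerrard,Sandier}.

{\it 2. Clusters:} Fix $\vartheta\in(0,1)$. Choose a maximal set of defects $z_1,\dots,z_N$ in $B_R$ with mutual distances at least $2\Delta^\vartheta$, containing two points at distance $\Delta$. Lemma \ref{th:clear} and \eqref{eq:upper} give $N\eta\vartheta T\le\Theta(b)T+C$, so $N$ is bounded independently of $T$.

Arrange $2\Delta^\vartheta$ and the distances $|z_i-z_j|$ in increasing order, $d_0\le\dots\le d_M=\Delta$. Keep only the indices $k$ with $\log(d_{k+1}/d_k)\ge\sqrt T$, and for these set $s_k=32d_k$ and $t_k=d_{k+1}/32$. Then
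\begin{equation}\label{eq:length}
\sum_k\log(t_k/s_k)\ge(1-\vartheta)T-O(\sqrt T).
\end{equation}

For such $k$, the relation $|z_i-z_j|\le d_k$ is an equivalence relation with at least two classes. Let $Z_k$ contain one point of each class. Every defect in $B_R$ is within $s_k/16$ of $Z_k$, and the points of $Z_k$ are at least $32t_k$ apart. Hence the annuli $A(s_k/4,4t_k)$ about the points of $Z_k$ are disjoint and free of defects. Their points have distance between $7d_k$ and $d_{k+1}/8$ from $\{z_1,\dots,z_N\}$, so the annuli for different $k$ are also disjoint. All of them lie in $B_{2\Delta}(x_0)$.

{\it 3. Burgers vectors:} Remove from $B_{R/2}$ the closed discs of radius $s_k/2$ about the points of $Z_k$. The remaining set is connected, and is crystalline by (A3). By Lemma \ref{th:rigid}, the holonomy around each hole is a translation. There is thus one chart on the whole set, and the Burgers vectors $b_z$, $z\in Z_k$, add up to $b$.

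No $b_z$ vanishes. Indeed, by \eqref{eq:upper} there is $s\in[s_k,t_k/2]$ with $\hat E(s,2s)\lesssim\sqrt T$. If $b_z=0$, Lemma \ref{th:fill}(i) would give $E_z(s)\lesssim\sqrt T$, whereas Lemma \ref{th:clear} gives $E_z(s)\ge\eta\vartheta T$. Therefore, by \eqref{eq:frank},
\begin{equation}\label{eq:gain}
\sum_{z\in Z_k}\Theta(b_z)\ge\Theta(b)+\gamma .
\end{equation}

{\it 4. Lower bound:} On each annulus we have $\hat E(s_k,t_k)\lesssim T$. By \eqref{eq:rigid}, $|b_z|\lesssim T^{1/4}$ and $\|\delta\|_{L^2}\lesssim T^{1/2}$. Since $q\ge0$, Theorem \ref{th:cons} and \eqref{eq:rigid} give
\[
(1+C_*\eps_0)\,\hat E(s_k,t_k)\ge\Theta(b_z)\log(t_k/s_k)-O(T^{3/4}),
\]
where $C_*$ depends only on $V$. Summing over $z$ and $k$, and using \eqref{eq:upper}--\eqref{eq:gain}, we obtain
\[
(1+C_*\eps_0)\,\Theta(b)\,T\ge(1-\vartheta)(\Theta(b)+\gamma)\,T-O(T^{3/4}).
\]
Choose $\eps_0$ and $\vartheta$ so that $(1+C_*\eps_0)\Theta(b)<(1-\vartheta)(\Theta(b)+\gamma)$. Then $T$ is bounded by a constant.
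\end{proof}

\section{Existence and Convergence}
\label{sec:exist}

\subsection{The far field}

\begin{proposition}\label{th:far}
Let $X$ be a ground state that is crystalline outside a disc, with Burgers vector $b\ne0$. If $E(X;B_r)\le\Theta(b)\log r+C$ for all $r\ge1$, then $X$ is a dislocation with Burgers vector $b$.
\end{proposition}

\begin{proof}
{\it 1. Decay of the misfit:} Let $x$ be an atom with $|x|$ large. For $s_0\le s\le|x|/32$, the annulus $A(s,2s)$ about $x$ is clean and has Burgers vector $0$. Lemma \ref{th:fill}(i) and hole filling give $E_x(s/4)\le\theta E_x(8s)$, with $\theta<1$. Iterating and using (V3), we get $m(X,x)^2\lesssim|x|^{-\alpha'}\log|x|$ for some $\alpha'>0$. Since also $\sum_{|x|<r}m^2\lesssim\log r$, it follows that $\sum_xm^3<\infty$.

{\it 2. The rotation at infinity:} Repeat the proof of Lemma \ref{th:rigid} with $t=\infty$. The rotations $Q_k$ converge, and we rotate $X$ so that their limit is $I$. Then \eqref{eq:chain} holds with $I$ in place of $Q_K$. For $p=3$ it gives $\delta\in L^3(A(s,\infty))$. For $p=2$ it gives $\|\delta\|^2_{L^2(A(s,r))}\lesssim\log r$. Hence $\|\delta\|_{L^2(A(t/2,t))}$ is bounded along a sequence $t\to\infty$. Theorem \ref{th:cons}, along this sequence, and the assumed energy bound show that $w=u-u_b$ satisfies
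\[
\sum_{|x|>2s}q(Dw(x))<\infty .
\]

{\it 3. Korn's inequality:} On a triangle with vertices $x,x_\rho,x_{\rho'}$ the function $u$ is affine. By \eqref{eq:bond}, $(\nabla w)\rho=D_\rho w(x)+O(\delta^2+|x|^{-2})$ there, and likewise for $\rho'$. From \eqref{eq:lincoer} and $\delta^4\lesssim\delta^3$ we deduce that $\sym\,\nabla w\in L^2$ outside a disc.

Korn's inequality on the annuli $A_k$, chained as in \eqref{eq:chain}, gives $\nabla w-\Omega\in L^2$ for a constant skew matrix $\Omega$. Since $\nabla w\in L^3$, we have $\Omega=0$. Finally, $\nabla w$ is constant on each triangle up to $O(|x|^{-2})$, so its local suprema are square integrable as well.
\end{proof}

\subsection{An a posteriori existence result}
Informally, the next theorem says:

{\it A finite minimizer that encloses the Burgers vector $b$, has moderate energy, and keeps its defects away from the edge of the atomistic region is close, near its core, to an exact dislocation.}

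\begin{theorem}\label{th:apost}
Assume {\rm(V1)--(V3)}, let $b$ satisfy Frank's rule strictly, and take $\eps_0,\alpha$ from Theorem \ref{th:core}. Let $X_n$ satisfy {\rm(A1)--(A4)} with $R_n\to\infty$ and $\omega_n\to0$, and let $x_n$ be a defect of $X_n$ in $B_{R_n}$. Then every subsequence of $X_n-x_n$ has a locally convergent subsequence, and every limit is a ground state and a dislocation with Burgers vector $b$.
\end{theorem}

\begin{proof}
The proof of Theorem \ref{th:core} applies with any defect as $x_0$. Translate so that $x_n=0$, and let $X$ be a subsequential limit. Limits of regular atoms are regular, so $X$ has no defects outside $\overline{B_{r_0}}$. On a fixed large annulus the labels converge along a subsequence. Hence $X$ is crystalline outside a disc and has Burgers vector $b$. The energy bound of Theorem \ref{th:core} passes to the limit by (V1). By Proposition \ref{th:far}, it suffices to show that $X$ is a ground state.

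Let $X'\in\Xs$ agree with $X$ outside $B_r$. Choose $r'>r+r_0+10r_1$ and $r''>r'+r_1$ so that the circles of these radii contain no atom of $X$. Put
\[
X_n'=(X'\cap B_{r'})\cup(X_n\setminus B_{r'}).
\]
Near $\partial B_{r'}$ the atoms of $X$ are regular, so their distances exceed $a$. Thus $X'_n\in\Xs$ for large $n$, and $X'_n\to X'$. New defects of $X'_n$ lie within distance $r''$ of $x_n$. By \eqref{eq:minimal},
\[
E(X'_n;B_{r''})-E(X_n;B_{r''})\ge-\omega_n(1+r'').
\]
Letting $n\to\infty$ gives $E(X')-E(X)\ge0$.
\end{proof}

\begin{remark}
Consider any energy-based QC method in which the atoms in $B_R$ enter only through their exact site energies. A minimizer over the positions and the number of these atoms satisfies (A1) with $\omega=0$. Conditions (A2)--(A4) can be read off from this minimizer. Nothing is assumed about the continuum model, the mesh or the interface, so ghost forces and the interface instabilities of \cite{OSZ} matter only through (A2)--(A4).

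The {\it a posteriori} theorem of \cite{Ortner} needs only a local minimizer and gives an error bound. In exchange, it requires a stability constant and a small residual, and is restricted to one dimension.
\end{remark}

\subsection{An a priori existence result}
We now construct configurations that satisfy (A1)--(A4). For large $r_3$, the set
\[
X^b=\{z:\ |z|>r_3,\ z-u_b(z)\in L\}
\]
is a configuration with finitely many defects. Let $\varrho(X)$ be the largest distance of a defect from the origin, or zero if there is no defect. On the configurations that agree with $X^b$ outside $B_R$, define
\[
\Phi_R(X)=E(X;B_{2R})+R^{-1/2}\varrho(X).
\]
This is the simplest atomistic/continuum scheme, in which the exterior is frozen at the elastic solution. The second term keeps the core away from the boundary. Let $X_R$ be any admissible configuration with $\Phi_R(X_R)\le\inf\Phi_R+R^{-1/2}$.

\begin{theorem}\label{th:main}
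Assume {\rm(V1)--(V3)}, and let $b\in L\setminus\{0\}$.
\begin{enumerate}
\item[(i)] If $b$ satisfies Frank's rule strictly, then there is a ground state that is a dislocation with Burgers vector $b$. Its energy satisfies \eqref{eq:log}. Moreover, the defects of $X_R$ lie in a disc whose radius is independent of $R$, and every local limit of the $X_R$, centred at a defect, as $R\to\infty$, is such a ground state.
\item[(ii)] If $b$ violates Frank's rule, then no ground state is a dislocation with Burgers vector $b$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By Remark \ref{rem:energy}, $\Phi_R(X_R)\le\Phi_R(X^b)+1\lesssim\log R$. Since $V\ge0$, this gives (A4) and $\varrho(X_R)\lesssim R^{1/2}\log R$. Hence (A2) holds for large $R$.

The exterior of $B_{2R^{2/3}}$ is then free of defects, and $X_R=X^b$ outside $B_R$. This gives (A3). If every defect of $X'$ is within distance $h$ of a defect of $X_R$, then $\varrho(X')\le\varrho(X_R)+h$. So (A1) holds with $\omega=R^{-1/2}$. Theorems \ref{th:core} and \ref{th:apost} now apply.

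(ii) Let $X$ be a ground state and a dislocation with Burgers vector $b=b_1+\dots+b_n$. For large $s$, the annulus $A(s,2s)$ is clean and has Burgers vector $b$. By \eqref{eq:log}, $\hat E(s,2s)$ is bounded. Lemma \ref{th:fill}(ii) gives
\[
\Theta(b)\log s\le\sum_j\Theta(b_j)\log s+C .
\]
Letting $s\to\infty$ shows that $b$ does not violate the rule.
\end{proof}

\begin{corollary}
For the pair potentials of Proposition \ref{th:pair}, including the stiff Morse potentials of Remark \ref{rem:morse}, there is a ground state dislocation with Burgers vector $b$ if and only if $b$ is one of the six shortest vectors of the triangular lattice.
\end{corollary}

\begin{proof}
By sixfold symmetry, $\Theta(b)$ is a multiple of $|b|^2$. The shortest vectors therefore satisfy the rule strictly. Any other non-zero lattice vector is $ja_1+ka_2$, where $a_1,a_2$ are adjacent shortest vectors, $j,k\ge0$ and $j+k\ge2$. It violates the rule because $j^2+jk+k^2>j+k$.
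\end{proof}

\begin{remark}
The closest earlier result is that of Hudson and Ortner \cite{HO}, who minimize a renormalized energy over scalar anti-plane displacements of a fixed lattice. That model is not frame indifferent, and it admits no voids, no interstitials and no change in the number of atoms. The relaxation of $\Theta$ over splittings appears as the limiting self-energy in the $\Gamma$-convergence results \cite{GLP}. Results of that kind determine the energy to leading order, but do not produce an equilibrium of an atomistic system.
\end{remark}

\subsection{Straight dislocations in three dimensions}
Let $L\subset\R^3$ be a Bravais lattice containing $\ell e_3$, and let $V$ satisfy (V1)--(V3) with balls and rotations of $\R^3$. We restrict all configurations, including competitors, to those with period $\ell e_3$, and count energies per period. The balls in the definitions of $m$, $\delta$ and charts remain balls. All other discs and annuli become cylinders and tubes parallel to $e_3$, and distances between defects are measured across $e_3$.

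The field $u_b$ has three components and depends on $(z_1,z_2)$. Accordingly, $p$ and $k$ take values in $\R^3$, and $\Theta$ is multiplied by $\ell$. In (A3) we also require that the lattice coordinate increases by $\ell e_3$ over one period.

\begin{theorem}\label{th:3d}
With these conventions, Theorems \ref{th:core}, \ref{th:apost} and \ref{th:main} hold for edge, screw and mixed Burgers vectors $b\in L\setminus\{0\}$.
\end{theorem}

\begin{proof}
Constants now also depend on $\ell$. The planar proofs apply with three additions.

{\it 1. Charts:} We use a translation-invariant partition of $L$ into tetrahedra. In a crystalline region, $\nabla\tilde\psi$ changes by $O(\eps_0)$ over one period. The holonomy of a period is therefore a translation by some $\tau\in L$ with $|\tau|=\ell+O(\eps_0)$. By discreteness $|\tau|=\ell$, and $\tau$ is constant on connected regions.

The only argument that meets a region not connected to one with $\tau=\ell e_3$ is the proof of Lemma \ref{th:clear}. It uses only Lemmas \ref{th:rigid} and \ref{th:fill}(i). For each of the finitely many other values of $\tau$, we apply these to a rotated copy of $L$ in which $\tau$ becomes $\ell e_3$.

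{\it 2. Rigidity:} Apply \eqref{eq:fjm} and Korn's inequality on $A_k\times(0,h_k)$, where $h_k$ is a multiple of $\ell$ comparable to the radius of $A_k$. By periodicity we obtain the planar estimates, per period. The mean of $\nabla\psi\,e_3$ is $e_3$, so we may choose $Q_k$ as the nearest rotation about $e_3$ to the mean of $\nabla\psi$. Normalizing $Q_K=I$ then preserves the period, and $u$ is periodic.

{\it 3. Estimates for $w$:} In Theorem \ref{th:cons}, apply Morrey's inequality in each plane $z_3={\rm const}$. Since $\delta$ is a local supremum, the $L^3$-norm of $\nabla w$ in such a plane and the oscillation of $w$ along a period are both $O(\|\delta\|_{L^3}+|b|)$. In Lemma \ref{th:fill}, the radial extension is made at fixed $z_3$, and $\bar w$ is the mean over the cylinder.
\end{proof}

\begin{remark}
Every Bravais lattice admits site energies satisfying (V1)--(V3). An example is the squared $L^2$-distance, with a smooth radial cut-off and minimized over rotations, between the mollified densities of $X-x$ and $L$. In three dimensions we have not verified the hypotheses for any of the empirical potentials in common use.
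\end{remark}

\section*{Conclusion}
We have shown that a crystal which is a non-degenerate minimizer of a finite-range, frame-indifferent energy carries dislocations as ground states. Frank's rule selects their Burgers vectors, and minimizers of atomistic/continuum approximations converge to them along subsequences.

The most important remaining question is whether the hessian at such a ground state is coercive for generic potentials. This is the hypothesis under which convergence rates are proved in \cite{EOS,LOSV}. We have also left open the case of equality in Frank's rule, interactions of infinite range such as the Lennard-Jones potential, and curved dislocation lines.

\end{document}
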